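# Free absorption and the isomorphism problem for weakly mixing free Araki–Woods factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the isomorphism problem for two opposite families of weakly mixing free Araki–Woods factors. First, we prove that the factor $T$ of the regular representation of $\mathbb R$ freely absorbs every amenable von Neumann algebra, with respect to any state. We deduce that $T$ is the only free Araki–Woods factor whose core is an amplified free group factor, and we find all representations that produce it. In particular, the joint measure class is not an isomorphism invariant. Second, for a generic spectral measure and any multiplicity, every isomorphism onto another free Araki–Woods factor comes from an equivalence of representations, up to an inner automorphism. Finally, we show that the free Bernoulli flow freely absorbs every flow on the hyperfinite $\mathrm{II}_1$ factor, up to cocycle conjugacy.

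## 1. Introduction and statement of the main results

Connes, Krieger and Haagerup classified the amenable factors with separable predual [Co76, Kr76, Ha87]. Exactly one of them is of type $\mathrm{III}_1$. Two ingredients of this uniqueness theorem make sense for every type $\mathrm{III}_1$ factor: Connes–Størmer transitivity [CS78] and the bicentralizer. Houdayer and Marrakchi recently proved that the bicentralizer is always trivial [HM26] (see also [Zh26]). By carrying both ingredients over to flows, they also classified the flows with full Connes spectrum on the hyperfinite $\mathrm{II}_1$ factor $R$.

Beyond amenability, the basic test case is the family of *free Araki–Woods factors* $\Gamma(U)$, which Shlyakhtenko attached to the orthogonal representations $U$ of $\mathbb R$ [Sh97]. We also write $\Gamma(\mu,m)$ when $U$ has spectral measure $\mu$ and multiplicity function $m$. The problem is to decide when two of these factors are isomorphic.

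For nontrivial almost periodic $U$, the group generated by the eigenvalues is a complete invariant [Sh97]. In general, Connes' $\tau$ invariant recovers the topology that $U$ induces on $\mathbb R$ [Sh04, Va05], and it already rules out classification by countable structures [STV19]. The natural candidate for a finer invariant is the *joint measure class* $\bigvee_{k\geq1}\mu^{*k}$.

Houdayer, Shlyakhtenko and Vaes proved that this class is an invariant when $\mu$ has an atom away from $0$, and classified a large family of such factors [HSV19]. Their method needs a nonamenable centralizer. It does not apply to weakly mixing representations, for which the centralizer is trivial. For the Lebesgue class $\lambda$, it was known that $\Gamma(\lambda+\delta_0,1)\not\cong\Gamma(\lambda+\delta_0,2)$ [Sh03]. The comparison of $\Gamma(\lambda+\delta_0,1)$ with $\Gamma(\lambda,1)$ remained open.

We show that both flexibility and rigidity occur in the weakly mixing case. All von Neumann algebras have separable predual, and *state* means faithful normal state.

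### 1.1. Free absorption and the Lebesgue factor

Let $T$ be the free Araki–Woods factor of the regular representation with infinite multiplicity, and let $\chi$ be its free quasi-free state.

**Theorem A.** *For every amenable von Neumann algebra $P$ and every state $\psi$ on $P$,*
$$(P,\psi)*(T,\chi)\cong T.$$

Absorption theorems were known for traces and for certain almost periodic states [Dy93, Sh97, Ho07], where the isomorphisms preserve the states. Here this is usually impossible, because $\chi$ has trivial centralizer.

Theorem A gives a uniqueness theorem. Write $U=U_{\rm ac}\oplus U_{\rm s}$ for the decomposition into absolutely continuous and singular parts, with eigenvectors included in $U_{\rm s}$.

**Theorem B.** *For an orthogonal representation $U$ of $\mathbb R$, the following are equivalent.*

1. $\Gamma(U)\cong T$.
2. *The continuous core of $\Gamma(U)$ is isomorphic to $L(\mathbb F_\infty)\bar\otimes\mathbb B(\ell^2)$.*
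3. *$U_{\rm ac}\neq0$ and $\dim U_{\rm s}\leq1$.*

*In particular, $\Gamma(\lambda+\delta_0,1)\cong\Gamma(\lambda,1)$, so the joint measure class is not an isomorphism invariant.*

Here is the idea of Theorem A. By Fell absorption, the bimodule that builds $B*T$ from $B$ does not depend on the state of $B$. So $\operatorname{Ad}(u)$, for a unitary $u\in B$, extends to an automorphism of $B*T$ that almost fixes $T$ whenever $u$ almost commutes with the state. Transitivity provides such unitaries that push $P$ into a spare copy of $T$.

The bimodule description of free products comes from [Sh99] and is used to build isomorphisms in [HSV19]. We conclude with a version of the one-sided Elliott intertwining [Rø02, Proposition 2.3.5]. Absorbing generators through small automorphisms is also the scheme of the announced isomorphism of the free group factors [OA26], which we do not use.

### 1.2. Rigidity for generic representations

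Suppose that the spectral measure $\mu$ of $U\neq0$ has no atoms. Let $\mu_+$ be its normalized restriction to $(0,\infty)$. We say that $U$ is of *Kronecker type* if the functions $e_t(x)=e^{itx}$ are dense in the group $L^0(\mu_+,\mathbb T)$, for convergence in measure. The multiplicity function is arbitrary.

This condition is generic among probability measures on $(0,\infty)$. Indeed, for each continuous $f:(0,\infty)\to\mathbb T$ and $\varepsilon>0$, the measures with $\int|e_t-f|\,d\mu_+<\varepsilon$ for some $t$ form an open set. By Kronecker's theorem, this set contains the dense set of measures with finite, rationally independent support. Countably many $f$ suffice, and having no atoms is generic as well.

**Theorem C.** *Let $U$ be of Kronecker type and let $V$ be any orthogonal representation of $\mathbb R$. Every isomorphism $\Gamma(U)\to\Gamma(V)$ has the form $\operatorname{Ad}(v)\circ\Gamma(O)$, for a unitary $v$ and a unique orthogonal equivalence $O$ from $U$ to $V$.*

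*In particular, $\Gamma(U)\cong\Gamma(V)$ if and only if $U\cong V$, and $\operatorname{Out}(\Gamma(U))$ is the group of orthogonal operators commuting with $U$.*

Thus these factors remember the whole multiplicity function, which neither the $\tau$ invariant nor the joint measure class can see. The proof extends a Connes cocycle from $\mathbb R$ to $L^0(\mu_+,\mathbb T)$ and untwists it along commuting subgroups, a step familiar from Popa's cocycle superrigidity [Po08]. Small subgroups take the place of spectral gap. Our use of particle numbers is suggested by Solecki's description of the representations of this group [So14].

### 1.3. Flows

In the dictionary of [HM26], type $\mathrm{III}_1$ factors correspond to flows, and changes of state correspond to cocycle perturbations. The analog of $T$ is the *free Bernoulli flow* $\beta$ on $L(\mathbb F_\infty)$. It translates the semicircular system indexed by $L^2(\mathbb R;\ell^2)$.

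**Theorem D.** *For every flow $\alpha$ on $R$, the free product flow $\alpha*\beta$ is cocycle conjugate to $\beta$.*

So the invariants that classify flows on $R$ all disappear in this free product.

### 1.4. Perspectives

Our results do not classify all free Araki–Woods factors. The main remaining case is that of mixing representations with singular spectrum. There the bimodule used for Theorem A depends on the state, and the large group used for Theorem C is absent.

## 2. Fock models and change of state

We show that the free product of $B$ with a free Araki–Woods factor depends only on a $B$-bimodule and its modular data. We then apply this to the regular representation.

### 2.1. Notation

We write $a\zeta b$ for the two actions of $B$ on its standard form $L^2(B)$, and $c(B)$ for its continuous core. We put $u\varphi u^*=\varphi(u^*\cdot u)$. The standard implementation $\widehat\theta$ of an automorphism $\theta$ commutes with $J$ and satisfies
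$$\widehat\theta(x\varphi^{1/2})=\theta(x)(\varphi\circ\theta^{-1})^{1/2}.$$

Let $U$ be an orthogonal representation. Denote by $H$ its complexification and by $J_H$ the conjugation. Write $U_t=\Delta_H^{it}$ and put
$$K=\{\xi\in\operatorname{dom}\Delta_H^{1/2}\mid J_H\Delta_H^{1/2}\xi=\xi\}.$$
The algebra $\Gamma(U)$ is generated on the full Fock space $\mathcal F(H)$ by the operators $s(\xi)=\ell(\xi)+\ell(\xi)^*$, for $\xi\in K$. The vacuum defines the free quasi-free state $\varphi_U$, whose modular group is the second quantization of $U$. An orthogonal equivalence $O$ induces an isomorphism $\Gamma(O)$.

We use the following facts [Sh97, Sh04, Va05].

- $\Gamma(U\oplus V)=\Gamma(U)*\Gamma(V)$.
- $\Gamma(U)$ is diffuse abelian if $\dim U=1$. It is a full nonamenable factor if $\dim U\geq2$.
- If $U\neq0$ is weakly mixing, then $\varphi_U$ has trivial centralizer and $\Gamma(U)$ is of type $\mathrm{III}_1$.

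### 2.2. The bimodule determines the algebra

For a von Neumann algebra $B$, put
$$\mathcal F(B,H)=\bigoplus_{n\geq0}\mathcal F_n(H),\qquad \mathcal F_n(H)=L^2(B)\otimes\big(H\otimes L^2(B)\big)^{\otimes n}.$$
The algebra $B$ acts from the left on the first leg and from the right on the last leg. For a state $\varphi$ on $B$, define
$$\ell_\varphi(\xi)\Xi=\varphi^{1/2}\otimes\xi\otimes\Xi,\qquad r_\varphi(\eta)\Xi=\Xi\otimes\eta\otimes\varphi^{1/2}.$$
Let $\mathcal M(\varphi,U)$ be generated by $B$ and the operators $s_\varphi(\xi)=\ell_\varphi(\xi)+\ell_\varphi(\xi)^*$, for $\xi\in K$.

This is the free product $(B,\varphi)*(\Gamma(U),\varphi_U)$ in standard form. To recover the usual free product Hilbert space, split each $L^2(B)$ into $\mathbb C\varphi^{1/2}$ and its complement. The projection onto $\mathcal F_0$ implements the expectation $E_B$. The modular group of $\varphi\circ E_B$ acts on the legs by $\Delta_\varphi^{it}$ and $U_t$, and $J$ reverses tensors and conjugates each leg. The commutant is generated by the right action of $B$ and the operators $r_\varphi(\eta)+r_\varphi(\eta)^*$, for $\eta\in J_HK$.

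A $B$-bimodular unitary $V:\mathcal F_1(H')\to\mathcal F_1(H)$ belongs to $B'\bar\otimes\mathbb B(H',H)\bar\otimes B$. Let $V_k$ be $V$ acting on the $k$-th copy of $H'$ and its two neighbors. These operators commute, because $B$ and $B'$ do. Define $\mathcal F(V)$ to be $1$ on $\mathcal F_0$ and $V_1\cdots V_n$ on $\mathcal F_n(H')$. It is a bimodular unitary, and $\mathcal F(V)^*=\mathcal F(V^*)$.

**Lemma 2.1.** *Let $\varphi,\psi$ be states on $B$ and put $w_t=[D\psi:D\varphi]_t$. Suppose that a bimodular unitary $V:\mathcal F_1(H')\to\mathcal F_1(H)$ commutes with $J$ and satisfies*
$$V(\Delta_\psi^{it}\otimes U'_t\otimes\Delta_\psi^{it})\Xi=w_t\big((\Delta_\varphi^{it}\otimes U_t\otimes\Delta_\varphi^{it})V\Xi\big)w_t^*.\tag{2.1}$$
*Then $\operatorname{Ad}\mathcal F(V)$ maps $\mathcal M(\psi,U')$ onto $\mathcal M(\varphi,U)$. It fixes $B$ and intertwines the expectations onto $B$.*

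*Proof.* Put $M=\mathcal M(\varphi,U)$ and take $\xi\in K'$. Then
$$s:=\mathcal F(V)s_\psi(\xi)\mathcal F(V)^*=\ell+\ell^*,\qquad \ell\,\Xi=V_1(\psi^{1/2}\otimes\xi\otimes\Xi).$$
We show that $s\in M$. It commutes with the right action $\rho$ of $B$, so it remains to consider $d=r+r^*$, where $r=r_\varphi(\eta)$ and $\eta\in J_HK$.

The operators $\ell$ and $r$ commute. On $\mathcal F_n$ with $n\geq1$, we also have $[\ell^*,r]=[\ell,r^*]=0$, since the operators act on disjoint legs. Hence $[s,d]$ vanishes on the complement of $\mathcal F_0$ and maps $\mathcal F_0$ to itself.

The right side of (2.1) is the modular group of $\psi\circ E_B$ applied to $V\Xi$. Therefore
$$\Xi_0=s\psi^{1/2}=V(\psi^{1/2}\otimes\xi\otimes\psi^{1/2})$$
is fixed by the Tomita operator of this state. So $\Xi_0$ lies in the closure of $M_{\rm sa}\psi^{1/2}$, and
$$\langle y\psi^{1/2},\Xi_0\rangle=\langle\Xi_0,y^*\psi^{1/2}\rangle\qquad(y\in M').$$
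For $y=\rho(b)^*d\rho(a)$, this says that $\langle[s,d]\rho(a)\psi^{1/2},\rho(b)\psi^{1/2}\rangle=0$. Thus $[s,d]=0$ and $s\in M$.

The hypotheses also hold for $V^*$, with $\varphi$ and $\psi$ exchanged. This gives the reverse inclusion. The last assertion follows from the definition of $\mathcal F(V)$. ∎

### 2.3. The regular representation

Let $H=L^2(\mathbb R;\mathcal L)$ with pointwise conjugation. We view elements of $\mathcal F_1(H)$ as functions on $\mathbb R$. For a continuous map $w:\mathbb R\to\mathcal U(B)$, define
$$V_w(\zeta\otimes\xi\otimes\zeta')(t)=\zeta w_t\otimes\xi(t)\otimes w_t^*\zeta'.\tag{2.2}$$
This is a bimodular unitary commuting with $J$.

**Proposition 2.2.** *Let $U$ be a multiple of the regular representation and put $M=(B,\varphi)*(\Gamma(U),\varphi_U)$.*

1. *Up to an isomorphism fixing $B$, the algebra $M$ does not depend on $\varphi$.*
2. *For $u\in\mathcal U(B)$, there is $\theta_u\in\operatorname{Aut}(M)$ that extends $\operatorname{Ad}(u)|_B$ and commutes with $E_B$. If $\|u_n\varphi u_n^*-\varphi\|\to0$, then $\theta_{u_n}(x)\to x$ strongly for every $x\in\Gamma(U)$.*

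*Proof.* We have $(U_r\xi)(t)=\xi(t-r)$. Let $\psi$ be a state on $B$ and put $w_t=[D\psi:D\varphi]_t$. The identities
$$\Delta_\psi^{ir}\zeta=w_r(\Delta_\varphi^{ir}\zeta)w_r^*,\qquad \sigma_r^\varphi(w_{t-r})=w_r^*w_t$$
show that $V_w$ satisfies (2.1). Lemma 2.1 gives (1).

For (2), take $\psi=u\varphi u^*$. The free product $\operatorname{Ad}(u)*\mathrm{id}$ is an isomorphism from $\mathcal M(\varphi,U)$ onto $\mathcal M(\psi,U)$. Put
$$\theta_u=\operatorname{Ad}\mathcal F(V_w)\circ(\operatorname{Ad}(u)*\mathrm{id}).$$
Then $\theta_u(s_\varphi(\xi))\varphi^{1/2}=V_w(\psi^{1/2}\otimes\xi\otimes\varphi^{1/2})$.

Suppose that $\psi_n=u_n\varphi u_n^*\to\varphi$. Then $\psi_n^{1/2}\to\varphi^{1/2}$, and the Connes cocycles tend to $1$ in the $*$-strong topology [Ta03, Theorem IX.1.19]. Since $\varphi^{1/2}$ is separating, $\theta_{u_n}(x)\to x$ strongly whenever $x$ is a polynomial in the $s_\varphi(\xi)$. The formula $\widehat\theta_{u_n}(x\varphi^{1/2})=\theta_{u_n}(x)\psi_n^{1/2}$ now shows that $\widehat\theta_{u_n}\to1$ on $L^2(\Gamma(U))$. The same formula then gives the conclusion for all $x\in\Gamma(U)$. ∎

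The next proposition is probably known to experts.

**Proposition 2.3.** *If $U\neq0$ is absolutely continuous, then $(\Gamma(U),\varphi_U)\cong(T,\chi)$.*

*Proof.* We first show that $(B,\varphi)*\Gamma(U)\cong(B,\varphi)*T$, preserving the states, for every type $\mathrm{III}_1$ factor $B$.

Let $L=L^2(\mathbb R;\ell^2)$, with the translations $\lambda_t$. Let $\mathcal R$ be the algebra of bimodular operators on $\mathcal F_1(L)$ that commute with $\Delta_\varphi^{it}\otimes\lambda_t\otimes\Delta_\varphi^{it}$. By the commutation theorem for crossed products, $\mathcal R$ is an amplification of $(B'\bar\otimes B)\rtimes\mathbb R$, for the flow $\operatorname{Ad}(\Delta_\varphi^{it}\otimes\Delta_\varphi^{it})$.

The product state on $B'\bar\otimes B$ is invariant under this flow, and its modular group is $\operatorname{Ad}(\Delta_\varphi^{-it}\otimes\Delta_\varphi^{it})$. So the core of the crossed product is the crossed product by the $\mathbb R^2$-action generated by these two flows. This core is the factor $c(B')\bar\otimes c(B)$. Hence $\mathcal R$ is a type $\mathrm{III}_1$ factor, and its nonzero projections are equivalent.

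The positive spectral subspaces $H_+$ of $U$ and $L_+$ of $L$ are nonzero subrepresentations of $L$. There is thus an equivariant bimodular unitary $V_+:\mathcal F_1(H_+)\to\mathcal F_1(L_+)$. Lemma 2.1, applied to $V_+\oplus JV_+J$ with $\psi=\varphi$, proves the claim.

Now write $U=U_1\oplus U_2$ with both summands nonzero. Applying the claim twice gives
$$\Gamma(U_1)*\Gamma(U_2)\cong\Gamma(U_1)*T\cong T*T\cong T.\qquad∎$$

## 3. Free absorption of amenable algebras

We prove Theorem A. The first lemma reduces it to constructing certain automorphisms. The next two provide the unitaries to which we apply Proposition 2.2.

**Lemma 3.1.** *Let $N\subset M$ be an inclusion with expectation, and view $L^2(N)\subset L^2(M)$. Suppose that for all finite sets $X\subset L^2(N)$ and $Y\subset L^2(M)$ and all $\varepsilon>0$, there is $\theta\in\operatorname{Aut}(M)$ with*
$$\|\widehat\theta\xi-\xi\|<\varepsilon\quad(\xi\in X),\qquad \operatorname{dist}(\widehat\theta\eta,L^2(N))<\varepsilon\quad(\eta\in Y).$$
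*Then there are such automorphisms $\theta_n$ for which $\Theta_n=\theta_1^{-1}\cdots\theta_n^{-1}$ converges pointwise strongly on $N$ to an isomorphism $N\to M$.*

*Proof.* Choose dense sequences $(\xi_j)$ in $L^2(N)$ and $(\eta_j)$ in $L^2(M)$. Start with $X_0=\emptyset$ and $\Theta_0=\mathrm{id}$. At step $n$, choose $\theta_n$ for
$$X=X_{n-1}\cup\{\xi_n\},\qquad Y=\{\widehat\Theta_{n-1}^*\eta_j\mid j\leq n\},\qquad\varepsilon=2^{-n}.$$
Pick $\zeta_{n,j}\in L^2(N)$ with $\|\widehat\Theta_n\zeta_{n,j}-\eta_j\|<2^{-n}$ for $j\leq n$. Let $X_n$ consist of $X$ and these vectors.

The unitaries $\widehat\Theta_n$ converge strongly on $L^2(N)$ to an isometry $W$, and $\|W\zeta_{n,j}-\eta_j\|\leq2^{1-n}$. So $W$ maps onto $L^2(M)$. From $\Theta_n(x)\widehat\Theta_n\xi=\widehat\Theta_nx\xi$, we get $\Theta_n(x)\to WxW^*$ strongly for $x\in N$. Hence $WNW^*\subset M$.

Since $W$ intertwines the modular conjugations, we also have $WN'W^*\subset M'$, with $N'$ taken on $L^2(N)$. Therefore $WNW^*=M$. ∎

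**Lemma 3.2.** *Let $N\subset B$ be type $\mathrm{III}_1$ factors with a faithful normal expectation $E$, and let $\varphi=\varphi\circ E$ be a state. Let $\omega$ be a state on $B$, and let $F\subset B$ be a unital finite dimensional subalgebra invariant under $\sigma^\omega$. For every $\varepsilon>0$, there is $u\in\mathcal U(B)$ with*
$$uFu^*\subset N,\qquad\|u\omega u^*-\varphi\|<\varepsilon.$$

*Proof.* The Connes–Størmer theorem says that any two states on a type $\mathrm{III}_1$ factor are approximately unitarily conjugate in norm [CS78]. We use it twice.

Choose matrix units $e^k_{ij}$ of $F$ that diagonalize $\omega|_F$, and put $\lambda_i^k=\omega(e^k_{ii})$. They are eigenoperators for $\sigma^\omega$. By the KMS condition, there are states $\omega_k$ on $e^k_{11}Be^k_{11}$ such that
$$\omega(x)=\sum_{k,i}\lambda^k_i\,\omega_k(e^k_{1i}xe^k_{i1}).$$
Choose a unital copy $(f^k_{ij})$ of these matrix units in $N$ and states $\nu_k$ on $f^k_{11}Nf^k_{11}$. Define a state on $N$ by
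$$\nu(x)=\sum_{k,i}\lambda^k_i\,\nu_k(f^k_{1i}xf^k_{i1}).$$
After conjugating these data by a unitary of $N$, we may assume that $\|\nu\circ E-\varphi\|<\varepsilon/2$.

By transitivity in the corners of $B$, there are partial isometries $v_k$ from $e^k_{11}$ to $f^k_{11}$ with $\|v_k\omega_kv_k^*-\nu_k\circ E\|<\varepsilon/2$. The unitary $u=\sum_{k,i}f^k_{i1}v_ke^k_{1i}$ satisfies $ue^k_{ij}u^*=f^k_{ij}$ and $\|u\omega u^*-\nu\circ E\|<\varepsilon/2$. ∎

**Lemma 3.3.** *Let $P$ be amenable. There are states $\psi_n\to\psi$ on $P$, converging in norm, and unital finite dimensional subalgebras $F_n$ invariant under $\sigma^{\psi_n}$, with the following property. Every $a\in P$ is the strong limit of a bounded sequence $a_n\in F_n$.*

*Proof.* The algebra $P$ is that of a hyperfinite nonsingular equivalence relation. For factors this is part of the classification [Co76, Kr76, Ha87], and the general case follows by disintegration and measurable selection.

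Let $\psi$ be the state given by the measure. An exhaustion by finite subrelations gives increasing finite type I subalgebras $P_k$ with dense union and $\psi$-preserving expectations $E_k$. Write $\psi|_{P_k}=\tau_k(h_k\,\cdot)$ for a tracial state $\tau_k$.

Choose increasing finite dimensional subalgebras $F_{k,m}$ that generate $P_k$. Let $h_{k,m}$ be the $\tau_k$-preserving expectation of $h_k$ onto $F_{k,m}$. The states $\tau_k(h_{k,m}E_k(\cdot))$ converge to $\psi$ in norm as $m\to\infty$, and their modular groups preserve $F_{k,m}$. Kaplansky's density theorem and a diagonal choice of $(k,m)$ finish the proof. ∎

**Proof of Theorem A.** By Proposition 2.2(1), we may assume that $\psi$ is the state of Lemma 3.3. Put $M=(P,\psi)*(T,\chi)$, and let $\varphi$ denote the free product state and its restrictions.

Fix $m\geq1$. Write $T=T_m*T^m$, where $T_m$ comes from the first $m$ copies of the regular representation and $T^m$ from the others. Then
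$$M=B*T_m,\qquad B=P*T^m.$$
The algebra $B$ is a type $\mathrm{III}_1$ factor by [Ue11, Theorem 3.4], because $T^m$ is diffuse and its modular flow is faithful.

Extend $\psi_n$ to $B$ through the expectation onto $P$. Lemma 3.2 gives $u_n\in\mathcal U(B)$ with
$$u_nF_nu_n^*\subset T^m,\qquad\|u_n\varphi u_n^*-\varphi\|\to0.$$
Let $\theta_n=\theta_{u_n}$ be given by Proposition 2.2, and put $\varphi_n=\varphi\circ\theta_n^{-1}$. Then $\varphi_n^{1/2}\to\varphi^{1/2}$ and $\widehat\theta_n\to1$ on $L^2(T_m)$. We claim that
$$\operatorname{dist}(\widehat\theta_n\eta,L^2(T))\to0\qquad(\eta\in L^2(P*T_m)).\tag{3.1}$$

It suffices to take $\eta=y_1\cdots y_r\varphi^{1/2}$, where each $y_j$ is an entire analytic element of $P$ or of $T_m$. For each $j$, there is a bounded sequence $z_{j,n}\in T$ with
$$\|(\theta_n(y_j)-z_{j,n})\varphi_n^{1/2}\|\to0.$$
If $y_j\in T_m$, take $z_{j,n}=y_j$. If $y_j=a\in P$, take $z_{j,n}=u_na_nu_n^*$, with $a_n$ as in Lemma 3.3. The displayed norm is then $\|(a-a_n)\varphi^{1/2}\|$.

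By analyticity, $y_{j+1}\cdots y_r\varphi^{1/2}=\varphi^{1/2}c_j$ for some $c_j\in M$. Applying $\widehat\theta_n$ and telescoping, we get
$$\widehat\theta_n\eta-z_{1,n}\cdots z_{r,n}\varphi_n^{1/2}=\sum_{j}z_{1,n}\cdots z_{j-1,n}\,(\theta_n(y_j)-z_{j,n})\,\varphi_n^{1/2}\,\theta_n(c_j).$$
The right side tends to $0$. Since $\varphi_n^{1/2}\to\varphi^{1/2}$, this proves (3.1).

As $m$ grows, $L^2(T_m)$ exhausts $L^2(T)$ and $L^2(P*T_m)$ exhausts $L^2(M)$. So Lemma 3.1 applies to $T\subset M$. ∎

## 4. Uniqueness of the Lebesgue factor

Theorem A supplies the isomorphisms in Theorem B. The obstruction comes from the coarseness theorem of Hayes, Jekel and Kunnawalkam Elayavalli [HJK25, Theorem 1.1]. It states that if $Q\subset L(\mathbb F_2)$ is maximal amenable, then $L^2(L(\mathbb F_2))\ominus L^2(Q)$ embeds in a multiple of the coarse $Q$-bimodule. The use of singular bimodules in this setting goes back to Hayes [Ha18].

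**Proof of Theorem B.** (3)⇒(1). The algebra $\Gamma(U_{\rm s})$ is abelian. By Proposition 2.3 and Theorem A,
$$\Gamma(U)=\Gamma(U_{\rm s})*\Gamma(U_{\rm ac})\cong\Gamma(U_{\rm s})*T\cong T.$$

(1)⇒(2) is Shlyakhtenko's computation of the core for the regular representation [Sh98].

(2)⇒(3). Let $N$ be the core, and let $A\cong L^\infty(\mathbb R)$ be generated by the unitaries implementing $\sigma^{\varphi_U}$. Take a nonzero projection $p\in A$ of finite trace. Embed $pNp\cong L(\mathbb F_\infty)$ in $L(\mathbb F_2)$, and choose a maximal amenable subalgebra $Q$ containing $Ap$.

Let $\xi\in K$ belong to the singular part, with spectral measure $\nu$. Consider the spectral measure of $ps(\xi)p$ for the two actions of $Ap$. It is absolutely continuous with respect to the image of $\lambda\otimes\nu$ under $(r,v)\mapsto(r+v,r)$, so it is singular on $\mathbb R^2$. All such spectral measures in $L^2(Q)^\perp$ are absolutely continuous, by the coarseness theorem. Hence $ps(\xi)p\in Q$.

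Thus $Ap$ and all these elements generate an amenable algebra. Letting $p$ increase to $1$, we see that $c(\Gamma(U_{\rm s}))$ is amenable. So is $\Gamma(U_{\rm s})$, which forces $\dim U_{\rm s}\leq1$. Finally, $U_{\rm ac}\neq0$ because $N$ is not abelian. ∎

## 5. Rigidity for representations of Kronecker type

We first show that an isomorphism preserves the free quasi-free states, up to an inner automorphism. We then identify the one-particle space intrinsically.

Fix $U$ of Kronecker type and put $G=L^0(\mu_+,\mathbb T)$. Extending $g\in G$ to $\mathbb R$ by $g(-x)=\overline{g(x)}$, we obtain orthogonal operators $g(\log\Delta_H)$. This continuous representation of $G$ sends $e_t$ to $U_t$.

For a Borel set $I\subset(0,\infty)$, let $G_I$ consist of the functions equal to $1$ outside $I$. These subgroups shrink to the identity as $\mu_+(I)\to0$. Since $\mu_+$ has no atoms, each $G_I$ is a finite product of arbitrarily small ones.

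**Lemma 5.1.** *Let $L_1,L_2$ be continuous unitary representations of $G$.*

1. $(L_1\otimes L_2)^{G_I}=L_1^{G_I}\otimes L_2^{G_I}$.
2. *Suppose that $L_1^G=L_2^G=0$, and let $p_I$ denote the projection onto the $G_{I^c}$-fixed vectors. Then $\sum_{I\in\mathcal P}p_I\to0$ strongly on $L_1\otimes L_2$, as the mesh $\max_{I\in\mathcal P}\mu_+(I)$ of the finite partition $\mathcal P$ tends to $0$.*

*Proof.* A continuous character of $G_I$ is trivial on all small subgroups, so it is trivial. Therefore $L_j\ominus L_j^{G_I}$ has no nonzero finite dimensional $G_I$-invariant subspace. This proves (1).

For (2), the projections $p_I$ on $L_j$ are orthogonal for disjoint sets $I$. As $\mu_+(I)\to0$, we have $p_{I^c}\eta\to\eta$, and hence $p_I\eta\to0$. By (1),
$$\Big\|\sum_{I\in\mathcal P}p_I(\eta_1\otimes\eta_2)\Big\|^2=\sum_{I\in\mathcal P}\|p_I\eta_1\|^2\|p_I\eta_2\|^2\leq\max_{I\in\mathcal P}\|p_I\eta_1\|^2\,\|\eta_2\|^2\to0.\qquad∎$$

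Now use a given isomorphism to identify $M=\Gamma(U)=\Gamma(V)$. Put $\varphi=\varphi_U$ and $\psi=\varphi_V$, and let $H'$ be the complexified space of $V$.

**Proposition 5.2.** *There is a unitary $v\in M$ with $\psi=v\varphi v^*$.*

*Proof.* Put $w_t=[D\psi:D\varphi]_t$ and $\pi_t=w_t\Delta_\varphi^{it}$, a unitary representation on $L^2(M)$. We will find an eigenvector of $\pi$.

*Step 1: Extension to $G$.* We use that $M$ is full, and that $\sigma^\psi_{t_n}\to1$ in $\operatorname{Out}(M)$ if and only if $V_{t_n}\to1$ strongly [Va05, Théorème 2.7].

Suppose that $e_{t_n}\to1$ in $G$. Then $\sigma^\varphi_{t_n}\to\mathrm{id}$, so $V_{t_n}\to1$ and $\sigma^\psi_{t_n}\to\mathrm{id}$. It follows that $\operatorname{Ad}(w_{t_n})\to\mathrm{id}$. By fullness, $w_{t_n}\to1$ modulo scalars [Co74].

Consequently, $e_t\mapsto V_t$ extends to a continuous orthogonal representation $g\mapsto V_g$ of $G$. Put $\sigma'_g=\Gamma(V_g)$. Likewise, $e_t\mapsto\mathbb T\pi_t$ extends to a continuous homomorphism from $G$ to $\mathcal U(L^2(M))/\mathbb T$.

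Let $\widetilde G$ be the group of pairs $(g,\pi)$ such that $\pi$ represents the image of $g$. It acts on $L^2(M)$ through $\pi$. By density, it is abelian and satisfies
$$\pi x\pi^*=\sigma'_g(x)\qquad(x\in M).\tag{5.1}$$
Let $\widetilde G_I$ be the preimage of $G_I$.

*Step 2: Small subgroups have eigenvectors.* If $\mu_+(I)$ is small enough, then $|\langle\pi\varphi^{1/2},\varphi^{1/2}\rangle|\geq1/2$ on $\widetilde G_I$. Consider the conjugates under $\widetilde G_I$ of the projection onto $\mathbb C\varphi^{1/2}$. The element of least Hilbert–Schmidt norm in their closed convex hull is nonzero and invariant. So $\widetilde G_I$ has a nonzero finite dimensional invariant subspace, and hence an eigenvector.

*Step 3: Combining eigenvectors.* We show that if $\widetilde G_I$ and $\widetilde G_{I'}$ have eigenvectors, then so does $\widetilde G_{I\cup I'}$. Let $\mathcal E\neq0$ be an eigenspace of $\widetilde G_I$. It is invariant under $\widetilde G$.

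Write $H'=H'_0\oplus H'_1$, where $H'_0$ is the space of $G_I$-fixed vectors, and put $Q=\Gamma(V|_{H'_0})$. By Lemma 5.1(1), $Q$ is the fixed point algebra of $\sigma'(G_I)$. The $\psi$-preserving expectation $E_Q(x)$ therefore lies in the weakly closed convex hull of the orbit of $x$. By (5.1), we get $Q\mathcal E\subset\mathcal E$ and
$$\langle x\zeta,\zeta'\rangle=\langle E_Q(x)\zeta,\zeta'\rangle\qquad(x\in M,\ \zeta,\zeta'\in\mathcal E).$$

Put $\mathcal W=\mathbb C\psi^{1/2}\oplus(\mathcal F(H')\otimes H'_1)$. This $G$-invariant subspace of $\mathcal F(H')$ is spanned by the vectors $a\psi^{1/2}$, where $a$ is $1$ or a Wick word whose last letter is in $H'_1$. For such $a$ and for $b\in Q$, the Wick formula gives
$$ab\psi^{1/2}=a\psi^{1/2}\otimes b\psi^{1/2}.$$
Thus $E_Q(a_1^*a_2)=\psi(a_1^*a_2)1$ for any two such words. Moreover, the products $ab$ span a weakly dense subspace of $M$. It follows that
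$$a\psi^{1/2}\otimes\zeta\longmapsto a\zeta$$
defines a $\widetilde G$-equivariant unitary from $\mathcal W\otimes\mathcal E$ onto $\overline{M\mathcal E}$.

The left submodule $\overline{M\mathcal E}$ equals $L^2(M)q$ for a nonzero projection $q\in M$. It is invariant under $\pi_t$, so $\sigma_t^\varphi(q)=q$. Since $\varphi$ has trivial centralizer, $q=1$. Hence $\mathcal W\otimes\mathcal E\cong L^2(M)$ contains an eigenvector of $\widetilde G_{I'}$.

Viewing this vector as a Hilbert–Schmidt operator, we obtain a nonzero finite dimensional $\widetilde G_{I'}$-invariant subspace of $\mathcal E$. It contains the required eigenvector.

*Step 4: Conclusion.* By Steps 2 and 3, there are a unit vector $\zeta$ and $c\in\mathbb R$ with $\pi_t\zeta=e^{ict}\zeta$ for all $t$. The functional $y\mapsto\langle\zeta y,\zeta\rangle$ is $\sigma^\varphi$-invariant, so it equals $\varphi$. Thus $\zeta=v\varphi^{1/2}$ for an isometry $v\in M$ satisfying $w_t\sigma_t^\varphi(v)=e^{ict}v$. Consequently,
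$$\sigma_t^\psi(vxv^*)=v\sigma_t^\varphi(x)v^*\qquad(x\in M).$$
So $vv^*$ is a minimal projection in the centralizer of $\psi$.

That centralizer is the fixed point algebra of $\sigma'(G)$, namely $\Gamma(V|_{(H')^G})$. It is either $\mathbb C$ or diffuse. Hence $(H')^G=0$ and $v$ is unitary. The state $v^*\psi v$ is $\sigma^\varphi$-invariant, so it equals $\varphi$. ∎

**Proof of Theorem C.** By Proposition 5.2, we may assume that $\varphi=\psi$. Then $\mathcal F(H)=\mathcal F(H')$, with the same vacuum and the same modular group. By density, the two representations of $G$ also agree. The space $H'$ has no nonzero $G$-fixed vector.

On $H$, the projection $p_I$ is the spectral projection of $I\cup(-I)$. Every $\xi\in H$ therefore satisfies $\xi=\sum_{I\in\mathcal P}p_I\xi$ for all finite partitions $\mathcal P$. By Lemma 5.1(2), its components in $(H')^{\otimes n}$ vanish for $n\geq2$. So $H\subset H'$.

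The modular data agree, so $K\subset K'$. For $\xi\in K$, the two operators $s(\xi)$ are elements of $M$ with the same value on the vacuum, and hence coincide. They generate $M$, so the full Fock space of the subspace $H\subset H'$ is all of $\mathcal F(H')$. This forces $H=H'$.

The resulting identification commutes with the conjugations and the representations. It is thus the complexification of an orthogonal equivalence $O$, and our isomorphism is $\Gamma(O)$.

Finally, an inner automorphism preserving $\varphi$ is implemented by a unitary in the trivial centralizer. This proves uniqueness of $O$ and the description of $\operatorname{Out}(\Gamma(U))$. ∎

## 6. Free absorption of flows

We prove Theorem D by the method of Section 3. In place of transitivity, we use the following embedding theorem of Houdayer and Marrakchi [HM26, Section 8.4]. If a flow $\gamma$ on a $\mathrm{II}_1$ factor $N$ has full Connes spectrum, then every flow on $R$ embeds equivariantly in the equicontinuous ultrapower $N^\omega_\gamma$.

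Let $S=L(\mathbb F_\infty)$ carry the flow $\beta$. This flow is ergodic with full spectrum, so it has full Connes spectrum. We use the Fock model of Section 2 with all modular groups trivial.

**Lemma 6.1.** *Let $B=R*S$ and $\gamma=\alpha*\beta$. There are unitaries $u_n\in B$ with $\|\gamma_t(u_n)-u_n\|_2\to0$ uniformly on compact sets, such that $\|u_nxu_n^*-E_S(u_nxu_n^*)\|_2\to0$ for all $x\in R$.*

*Proof.* Write $S=S_1*S_2$ for two copies of the free Bernoulli flow, and put $B_1=R*S_1$. Fix a finite set $X$ in the unit ball of $R$, and numbers $L,\varepsilon>0$.

Every embedding $R\to S_1^\omega$ lifts to a sequence of embeddings into $S_1$. The embedding theorem therefore gives $\Phi:R\to S_1$ with
$$\|\beta_{-t}\Phi(x)-\Phi(\alpha_{-t}(x))\|_2<\varepsilon\qquad(x\in X,\ 0\leq t\leq L).$$
Choose a matrix subfactor $F\subset R$, with matrix units $e_{ij}$, that contains all these $\alpha_{-t}(x)$ up to $\varepsilon$ in $\|\cdot\|_2$. Choose $v\in\mathcal U(B_1)$ implementing $\Phi$ on $F$.

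Let $e\in\ell^2$ be a unit vector orthogonal to its conjugate, and put
$$\Xi_0=\sum_{i,j}ve_{ij}\otimes e\otimes e_{ji}\in L^2(B_1)\otimes\ell^2\otimes L^2(B_1).$$
Then $\Phi(y)\Xi_0=\Xi_0y$ for $y\in F$. Moreover, $\langle b\Xi_0,\Xi_0\rangle=\langle\Xi_0b,\Xi_0\rangle=\tau(b)$ for $b\in B_1$. In the Fock model of $B=B_1*S_2$, consider the one-particle vector
$$\Xi(t)=L^{-1/2}1_{[0,L]}(t)\,\gamma_t(\Xi_0).$$

The creation operators $\ell(\Xi)$ and $\ell(J\Xi)$ are isometries with orthogonal ranges. So $z=\ell(\Xi)+\ell(J\Xi)^*$ is a standard circular element. It belongs to $B$, as one sees by approximating $t\mapsto\gamma_t(\Xi_0)$ by step functions. Since $z\widehat1=\Xi$, we have
$$\|\gamma_r(z)-z\|_2^2\leq2|r|/L,\qquad\|\Phi(x)z-zx\|_2\leq3\varepsilon\quad(x\in X).$$

Now let $L\to\infty$ and $\varepsilon\to0$, with $X$ exhausting a dense set. We obtain a circular element $Z$ in the fixed part of $B^\omega_\gamma$ that intertwines $R$ with a subalgebra of $S^\omega$. It has trivial kernel, so its polar part is a fixed unitary with the same property. Lift this unitary and pass to a subsequence. ∎

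**Proof of Theorem D.** Put $M=R*S$ and $\gamma=\alpha*\beta$. As in Section 3, write $S=S_m*S^m$ and $M=B*S_m$, where $B=R*S^m$.

For $u\in\mathcal U(B)$, put $w_t=u\gamma_t(u^*)$. With trivial modular groups, the unitary $V_w$ of (2.2) satisfies the hypotheses of Lemma 2.1. So
$$\theta_u=\operatorname{Ad}\mathcal F(V_w)\circ(\operatorname{Ad}(u)*\mathrm{id})$$
is a trace-preserving automorphism of $M$. It extends $\operatorname{Ad}(u)|_B$ and sends $s(\xi)$ to the element with vector $V_w(\widehat1\otimes\xi\otimes\widehat1)$. Using $\gamma_r(w_{t-r})=w_r^*w_t$, we check on these generators that
$$\theta_u\gamma_r\theta_u^{-1}=\operatorname{Ad}(w_r)\circ\gamma_r.$$

Take $u_n\in B$ from Lemma 6.1. The corresponding cocycles tend to $1$ uniformly on compact sets. Hence $\theta_{u_n}\to\mathrm{id}$ pointwise on $S_m$, while $\theta_{u_n}$ moves each element of $R*S_m$ asymptotically into $S$.

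Lemma 3.1 therefore applies to $S\subset M$. At its $n$-th step, we may also require that the cocycle $w^{(n)}$ of $\theta_n$ satisfies
$$\sup_{|t|\leq n}\|w^{(n)}_t-1\|_2<2^{-n}.$$
Then $\Theta_n\gamma_t\Theta_n^{-1}=\operatorname{Ad}(c^{(n)}_t)\circ\gamma_t$, for the $\gamma$-cocycles defined by
$$c^{(0)}=1,\qquad c^{(n)}_t=\Theta_n(w^{(n)}_t)^*\,c^{(n-1)}_t.$$
They converge uniformly on compact sets to a cocycle $c$. The limiting isomorphism $\Theta:S\to M$ satisfies $\Theta\beta_t\Theta^{-1}=\operatorname{Ad}(c_t)\circ\gamma_t$. ∎
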